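\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Ordinary forms of partial weight one]{Universal norms in Lubin--Tate families and finiteness of ordinary Hilbert modular forms of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
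\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\begin{abstract}
We study classical points of partial weight one in Hida families over a totally real field $F$ in which an odd prime $p$ is inert. If $F$ has odd degree, we prove that only finitely many $p$-ordinary newforms of given level and weight $(k,1,\dots,1)$, with $k$ arbitrary, are without complex multiplication. In even degree this holds under a local or a residual hypothesis. The proof combines a vanishing theorem for universal norms in families with the fact, also proved here, that the Iwasawa algebra is integrally closed in the ring of functions on the Lubin--Tate character variety.
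\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $d\geq 2$, let $\Sigma$ be the set of its real embeddings and let $\fn$ be a non-zero ideal of its ring of integers. A Hilbert newform $f$ of weight $\bk=(k_\sigma)_{\sigma\in\Sigma}$ has \textit{partial weight one} if the set $J=\{\sigma\mid k_\sigma=1\}$ is neither empty nor all of $\Sigma$. We always take the $k_\sigma$ of the same parity, hence odd. Jarvis \cite{Jar97} attaches to such a form a $p$-adic representation $\rho_f$ of $G_F$.

There is no dimension formula in these weights. Hecke characters of CM extensions of $F$ provide examples, and it was a folklore question whether any others exist. Moy and Specter \cite{MS15} found two, of weight $(5,1)$ over $\QQ(\sqrt5)$, and all other forms in the range of their search have complex multiplication. This raises the problem whether, in a given level, there are only finitely many non-CM newforms of weight $(k,1,\dots,1)$ as $k$ varies.

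For ordinary forms this is a question about Hida families. Over $\QQ$, Ghate and Vatsal \cite{GV04} showed that a family with infinitely many classical points of weight one is CM, and \cite{BGV13} treats parallel weight one over $F$. Both arguments use that the Galois representations have finite image, which is false in partial weight one. Stubley \cite{Stu23} gave a second proof over $\QQ$ with a view towards partial weight one, and described how it might apply there. A similar problem for Bianchi forms was studied by Calegari and Mazur \cite{CM09}.

Let $p$ be an odd prime which is inert in $F$ and prime to $\fn$. We consider the following conditions on $f$.
\begin{enumerate}[(A)]
\item The degree $d$ is odd.
\item The group $\rho_f(G_{F_v})$ is non-abelian for some finite place $v\nmid p$.
\item We have $p\geq7$ and $\bar\rho_f$ is irreducible on $G_{F(\mu_p)}$.
\end{enumerate}
Our main result settles the ordinary case of the problem at inert primes when $d$ is odd.

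\begin{introtheorem} (cf. Corollary \ref{cor:finite})
There are only finitely many $p$-ordinary newforms without complex multiplication, of level dividing $\fn$ and of weight $(k,1,\dots,1)$ for some $k$, which satisfy one of \textup{(A)}, \textup{(B)}, \textup{(C)}.
\end{introtheorem}

When several weights vary we obtain a density statement, whose first part needs none of the three conditions.

\begin{introtheorem} (cf. Theorem \ref{thm:main})
Fix $J$ and let $r=d-|J|$. Among the weights $\bk$ with $k_\sigma=1$ exactly for $\sigma\in J$ and with all entries at most $X$, all but $O(X^{r-1})$ have the following property. If $f$ is a $p$-ordinary newform of weight $\bk$ and level dividing $\fn$, then
\begin{enumerate}[(i)]
\item the restriction of $\rho_f$ to the decomposition group at $p$ is a sum of two characters;
\item if one of \textup{(A)}, \textup{(B)}, \textup{(C)} holds, then $f$ has complex multiplication.
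\end{enumerate}
\end{introtheorem}

The conditions enter only in passing from (i) to (ii), where we quote theorems of Zhao \cite{Zha14} and Pilloni--Stroh \cite{PS16}. We have not been able to remove them in even degree, and we prove nothing about non-ordinary forms.

The source of both theorems is local. Let $K=F\otimes\QQ_p$ and let $\Lambda$ be the Iwasawa algebra of $1+po_K$. A Hida family with fixed determinant gives a domain $R$ which is finite over $\Lambda$, a character $\delta\colon G_K\to R^\times$ and an extension class $c\in H^1(K,R(\delta))$. Since $p$ is inert, the weights $(k,1,\dots,1)$ are Zariski dense in $\operatorname{Spec}\Lambda$, so no ideal of $\Lambda$ detects them. They lie on an analytic curve, the character variety of Schneider and Teitelbaum \cite{ST01}. In general, with $S=\Sigma\setminus J$, the weights in question lie on the $r$-dimensional variety $\fX_S$ of characters whose Sen weights vanish at $J$. At a classical point the class $c$ is de Rham at the embeddings in $J$, and we show that this rarely happens.

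\begin{introtheorem} (cf. Theorem \ref{thm:local})
Suppose that $c$ is not $R$-torsion. The points of $\fX_S$ above which some specialisation of $c$ is de Rham at $J$ form a nowhere dense closed analytic subset.
\end{introtheorem}

Let us describe the proof. If the assertion fails, then $c$ is de Rham at $J$ along a whole irreducible component of the preimage of $\fX_S$. Now $\fX_S$ contains all finite order twists of a character with Hodge--Tate weights $0$ and $1$. At such points the condition says that $c$ is de Rham, so that $c$ resembles a universal norm of a formal group. These are known to vanish in the absence of a multiplicative part (cf. \cite{Haz74}, \cite{CG96}).

Two things are needed to turn this into a proof. First, $\delta$ contains an unramified character which varies in the family, and we extend the vanishing to this situation in Proposition \ref{prop:norms}. Second, the argument requires the de Rham property at \textit{all} points above a given character, and a single component need not contain them. We therefore show that the preimage of $\fX_S$ is connected away from the branch locus. This follows from the fact that $\Lambda$ is integrally closed in the ring of functions on the character variety (cf. Theorem \ref{thm:integral}). The latter is a special case of the conjecture that all bounded functions on that variety are measures, for which see \cite{BSX20}, \cite{AB24} and the recent articles \cite{BSS26}, \cite{Col26}. We give a short direct proof which is independent of these works.

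\section{General notation and preliminaries}

Let $p$ be odd and let $K/\QQ_p$ be unramified of degree $d\geq2$. We fix a finite extension $E\subset\overline{\QQ}_p$ of $K$, put $\Sigma=\Hom(K,E)$ and fix a partition $\Sigma=S\sqcup J$ into two non-empty sets.

Let $\chi\colon G_K\to o_K^\times$ be the Lubin--Tate character of the uniformiser $p$ and let $\epsilon$ be the cyclotomic character. On inertia we have $\epsilon=N_{K/\QQ_p}\circ\chi$. We normalise Hodge--Tate weights such that $\epsilon$ has weight $1$. Then $\sigma\circ\chi$ is crystalline, of weight $1$ at $\sigma$ and $0$ elsewhere. We write $\chi_S(a)=\prod_{\tau\in S}\tau(a)$ for $a\in o_K^\times$ and view $\chi_S$ also as a character of $G_K$ via $\chi$.

Let $K_n$ be the field cut out by $\chi$ modulo $p^{n+1}$. It is totally ramified over $K$, with Galois group $Q_n=(o_K/p^{n+1})^\times$. We put $K_\infty=\bigcup K_n$, $\Gamma=1+po_K$ and $\Gamma_n=\Gamma^{p^n}$, so that $\Gamma/\Gamma_n$ is the $p$-Sylow subgroup of $Q_n$.

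\subsection{The Iwasawa algebra and character varieties}

Let $\Lambda=o_E\llbracket\Gamma\rrbracket$ and $\Lambda_{\CC_p}=\CC_p\otimes_{o_E}\Lambda$. We view their elements as measures on $\Gamma$. The norm $\|\mu\|$ of a measure equals its Gauss norm in the variables $T_i=[\gamma_i]-1$, where $\gamma_1,\dots,\gamma_d$ is a basis of $\Gamma$. The letter $\eta$ always denotes a character of $\Gamma$ of finite order.

\begin{lem}\label{lem:isometry}
For $\mu\in\Lambda_{\CC_p}$ we have $\|\mu\|=\sup_\eta|\mu(\eta)|$.
\end{lem}
\begin{proof}
The inequality $\geq$ is clear. The coefficients of $\mu$ lie in a compact subset of $\CC_p$, so their absolute values can only accumulate at $0$. After scaling we may assume that $\|\mu\|=1$ and that each coefficient is a unit or has absolute value at most some $C<1$. Let $T^\beta$ be the lexicographically smallest monomial with unit coefficient.

Choose $\eta$ such that the valuations $v_i=v_p(\eta(\gamma_i)-1)$ satisfy $v_i>\sum_{j>i}\beta_jv_j$ for all $i$ and such that $v=\sum\beta_iv_i$ satisfies $p^{-v}>C$. Then the term $T^\beta$ strictly dominates all others, and $|\mu(\eta)|=p^{-v}$. Such $\eta$ exist with $v$ arbitrarily small.
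\end{proof}

Let $\cW$ be the rigid generic fibre of $\operatorname{Spf}\Lambda$. It parametrises the continuous characters $\kappa$ of $\Gamma$. The weights $w_\sigma(\kappa)$ are defined by
$$\log\kappa(\gamma)=\sum_{\sigma\in\Sigma}w_\sigma(\kappa)\,\sigma(\log\gamma).$$
The map $w\colon\cW\to\mathbb{A}^\Sigma$ is a surjective \'etale homomorphism, whose kernel consists of the characters of finite order.

\begin{defn}
We denote by $\fX_S\subset\cW$ the closed subgroup defined by $w_\sigma=0$ for all $\sigma\notin S$. For $S=\{\tau\}$ we write $\fX_\tau$.
\end{defn}

Thus $\fX_S$ is smooth of dimension $|S|$ and contains all characters of finite order. The curve $\fX_\tau$ is the character variety of $\Gamma\cong o_K$ for the embedding $\tau$. By \cite[Theorem 3.6]{ST01} it becomes isomorphic over $\CC_p$, as a group, to the open unit disc with a Lubin--Tate group law $\oplus$. Let $t$ be the resulting coordinate. The ring of bounded functions on $\fX_{\tau,\CC_p}$ is
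$$B=o_{\CC_p}\llbracket t\rrbracket[1/p],$$
and its supremum norm $\|\cdot\|$ is the Gauss norm, which is multiplicative. By Lemma \ref{lem:isometry} the restriction map $\Lambda_{\CC_p}\to B$ is isometric, and we view it as an inclusion. Let $\partial$ be a non-zero invariant derivation on $\fX_\tau$ and let $T_\eta$ be the translation by $\eta$, an isometric automorphism of $B$.

\begin{lem}\label{lem:disc} The following hold.
\begin{enumerate}[(i)]
\item The operators $\partial$ and $T_\eta$ preserve $\Lambda_{\CC_p}$.
\item For $g\in B$ the function $T_\eta g$ lies in the closure of $\CC_p[\partial]g$ in $B$.
\item If $g\in B$ vanishes at all characters of finite order, then $g=0$.
\end{enumerate}
\end{lem}
\begin{proof}
On measures $T_\eta$ is the multiplication by the function $\eta$, and $\partial$ is a scalar multiple of the multiplication by $\tau\circ\log$. This gives (i).

For (ii) write $g(t\oplus z)=\sum_n z^nD_ng(t)$. By Taylor's formula for a formal group in characteristic zero, $D_n$ is a polynomial in $\partial$ with constant coefficients. Since $t\oplus z$ has integral coefficients we have $\|D_ng\|\leq\|g\|$. Hence the series converges in $B$ for $z=t(\eta)$.

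In (iii) the function $g$ is divisible by the Lubin--Tate logarithm in the ring of all functions on the disc. The logarithm is unbounded, and so is every non-zero multiple of it.
\end{proof}

\begin{lem}\label{lem:Xconnected}
Let $0\neq\Delta\in\Lambda$. The locus $\fX_S^\circ\subset\fX_S$ where $\Delta\neq0$ is connected, and it meets $\fX_\tau$ for every $\tau\in S$.
\end{lem}
\begin{proof}
The multiplication map $\prod_{\tau\in S}\fX_\tau\to\fX_S$ is surjective, because $w$ is surjective and each $\fX_\tau$ contains its kernel. The source is geometrically connected, so $\fX_S$ is connected. By Lemma \ref{lem:isometry} the function $\Delta$ is non-zero on $\fX_\tau$, so its zero locus is nowhere dense in $\fX_S$. A bounded function on a smooth rigid space extends across a nowhere dense analytic subset (cf. \cite{Bar76}). Applying this to idempotents gives the claim.
\end{proof}

\subsection{Partially de Rham classes}

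Let $\delta$ be a continuous character of $G_K$ with values in a finite extension of $E$. Following Ding \cite{Din17}, we say that $c\in H^1(K,\delta)$ is \textbf{de Rham at} $\sigma$ if its image in $H^1(K,\Bdr\otimes_{K,\sigma}\delta)$ is zero. It is de Rham at $J$ if this holds for all $\sigma\in J$. The classes which are de Rham at $\Sigma$ form the group $H^1_g(K,\delta)$.

\begin{lem}\label{lem:sen}
Let $V$ be the extension of the trivial character by $\delta$ with class $c$.
\begin{enumerate}[(i)]
\item If $\delta$ has weight $1$ at $\sigma$, then $c$ is de Rham at $\sigma$.
\item If $\delta$ has weight $0$ at $\sigma$, then $c$ is de Rham at $\sigma$ if and only if the $\sigma$-component of the Sen operator of $V$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
If the weight of $\delta$ at $\sigma$ is a positive integer, then $H^1(K,\Bdr^+\otimes_{K,\sigma}\delta)=0$ by Tate's computation of the cohomology of $\CC_p(n)$. This proves (i).

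Suppose that the weight is $0$. If $c$ is de Rham at $\sigma$, then $V$ is Hodge--Tate at $\sigma$ with both weights $0$, so its Sen operator vanishes there. Conversely, if the operator vanishes, then $\CC_p\otimes_{K,\sigma}V$ is trivial and $c$ dies in $H^1(K,\CC_p\otimes_{K,\sigma}\delta)$. The group $H^1(K,\Bdr^+\otimes_{K,\sigma}\delta)$ injects into the latter, by the first sentence applied to $\delta\epsilon$.
\end{proof}

\section{Universal norms in Lubin--Tate families}

\subsection{Integral functions on the character variety}

\begin{thm}\label{thm:integral}
Let $g\in\mathcal{O}(\fX_\tau)$ be integral over $\Lambda$. Then $g\in\Lambda$.
\end{thm}
\begin{proof}
By integrality $g$ lies in $B$ and $\|g\|\leq1$. Let $\mathcal{E}$ be the completion of the fraction field of $B$. Let $L\subset\mathcal{E}$ be the fraction field of $\Lambda_{\CC_p}$ and let $\cL$ be its closure. Put $\cL'=\cL(g)$ and $N=[\cL':\cL]$. The field $\cL'$ is complete, hence closed in $\mathcal{E}$.

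The $T_\eta$ extend to isometries of $\mathcal{E}$ which preserve $\cL$. We claim that they preserve $\cL'$. Indeed, $\partial$ preserves $L$ and therefore also its finite separable extension $L(g)$. Hence $\CC_p[\partial]g\subset\cL'$, and $T_\eta g\in\cL'$ by Lemma \ref{lem:disc}.

Let $H_m$ be the group of characters of $\Gamma/\Gamma_m$. For $\gamma\in\Gamma$ consider the continuous operator
$$\Res_{\gamma,m}=p^{-md}\sum_{\eta\in H_m}\eta(\gamma)^{-1}T_\eta$$
on $\mathcal{E}$. It is linear over the $H_m$-invariants. On measures it is the restriction to the coset $\gamma\Gamma_m$, so it has norm at most $1$ on $\Lambda_{\CC_p}$. Every element of $L$ is a fraction with $H_m$-invariant denominator. It follows that $\Res_{\gamma,m}$ has norm at most $1$ on $\cL$.

We now bound it on $\cL'$, uniformly in $m$. Let $\cL_m$ and $\cL'_m$ be the fields of $H_m$-invariants. They are complete. Since $H_m$ acts faithfully on $\cL$, Galois descent gives $\cL'=\cL\otimes_{\cL_m}\cL'_m$. By \cite[2.6.2]{BGR84} there is a basis $f_1,\dots,f_N$ of $\cL'_m$ over $\cL_m$ with
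$$\Big\|\sum_ja_jf_j\Big\|\geq\tfrac12\max_j\|a_jf_j\|\qquad\text{for all }a_j\in\cL_m.$$
Let $f_1^\vee,\dots,f_N^\vee$ be the dual basis for the trace form. The coefficient of $f_i$ in the element $1/f_i^\vee$ is $\Tr(1)=N$. The above inequality therefore gives
$$\|f_i\|\,\|f_i^\vee\|\leq2|N|^{-1}.$$
We have $g=\sum_i\Tr_{\cL'/\cL}(gf_i^\vee)f_i$, and the trace does not increase norms because $\cL$ is complete. As the $f_i$ are $H_m$-invariant, we obtain
\begin{equation}\label{eq:bound}
\|\Res_{\gamma,m}g\|=\Big\|\sum_i\Res_{\gamma,m}\big(\Tr_{\cL'/\cL}(gf_i^\vee)\big)f_i\Big\|\leq2|N|^{-1}.
\end{equation}

Let $\nu$ be the linear form on locally constant functions on $\Gamma$ with $\nu(\eta)=g(\eta)$ for all $\eta$. Its value on the coset $\gamma\Gamma_m$ is the value of $\Res_{\gamma,m}g$ at the trivial character. These values lie in $E$ by Galois invariance and are bounded by \eqref{eq:bound}. Hence $\nu\in\Lambda[1/p]$. Now $g=\nu$ by Lemma \ref{lem:disc} (iii), and $\nu\in\Lambda$ by Lemma \ref{lem:isometry}.
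\end{proof}

\subsection{Families of characters}

\begin{defn}
A \textbf{Lubin--Tate family} is a pair $(R,\delta)$ of the following kind. The ring $R\supseteq\Lambda$ is a domain which is finite over $\Lambda$, and $\delta\colon G_K\to R^\times$ is a continuous character with $\delta(h)=[\chi(h)]$ for all $h$ in the inertia group such that $\chi(h)\in\Gamma$.
\end{defn}

Let $(R,\delta)$ be such a family. By local class field theory $\delta$ is the product of the tautological character $G_K\to o_K^\times\to\Gamma\subset\Lambda^\times$, a character of $Q_0$ with values in $o_E^\times$, and an unramified character. We denote the value of the last one at Frobenius by $\alpha\in R^\times$.

The rigid generic fibre of $\operatorname{Spf}R$ is finite over $\cW$. If $x$ is a point of it above $\kappa$, then $\delta_x$ has Sen weight $w_\sigma(\kappa)$ at $\sigma$. Choose $0\neq\Delta\in\Lambda$ such that $R[1/\Delta]$ is free and \'etale over $\Lambda[1/\Delta]$. We denote by $\fY_S$ and $\fY_S^\circ$ the preimages of $\fX_S$ and $\fX_S^\circ$. Then $\fY_S^\circ$ is finite \'etale over $\fX^\circ_S$, in particular smooth.

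\begin{prop}\label{prop:connected}
The space $\fY_S^\circ$ is connected.
\end{prop}
\begin{proof}
Let $N$ be the degree of the covering and let $e$ be an idempotent function on $\fY_S^\circ$. By Lemma \ref{lem:Xconnected} its trace to $\fX_S^\circ$ is a constant $m$, and we have to show that $m\in\{0,N\}$. This can be checked above $\fX_\tau^\circ$ for some $\tau\in S$, so we may assume $S=\{\tau\}$.

Let $a\in R$. Its characteristic polynomial has coefficients in $\Lambda$, because $\Lambda$ is normal. At each point of $\fX_\tau^\circ$ the value of $\Tr(ea)$ is a sum of $m$ of the roots of this polynomial. Hence $\Tr(ea)$ is annihilated by the monic polynomial in $\Lambda[X]$ whose roots are all such sums. In particular it is bounded and extends to $\fX_\tau$. By Theorem \ref{thm:integral} it lies in $\Lambda$.

Let $a_1,\dots,a_N\in R$ be a basis of $R[1/\Delta]$ with dual basis $a_j^\vee$ for the trace form. Then $e=\sum_j\Tr(ea_j)a_j^\vee$ lies in the image of $R[1/\Delta]\to\mathcal{O}(\fY_\tau^\circ)$. This map is injective, since $R[1/\Delta]$ is free over $\Lambda[1/\Delta]$ and $\Lambda$ injects into $\mathcal{O}(\fX_\tau^\circ)$. As $R$ is a domain, $e$ is $0$ or $1$.
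\end{proof}

\subsection{Vanishing of universal norms}

Let $\fa_n\subset\Lambda$ be the ideal generated by the elements $[\gamma]-\chi_S(\gamma)$ with $\gamma\in\Gamma_n$. The ring $(\Lambda/\fa_n)[1/p]$ is the product of the residue fields of $\cW$ at the points $\chi_S\eta$ with $\eta$ trivial on $\Gamma_n$. We put
$$T_n=R(\delta)/\fa_nR(\delta),\qquad V_n=T_n[1/p],\qquad M_n=T_n(\chi_S^{-1}).$$
The action of $G_{K_n}$ on $M_n$ is unramified, so $V_n$ is de Rham.

\begin{prop}\label{prop:norms}
Suppose that $R$ is free over $\Lambda$. If the image $c_n$ of $c\in H^1(K,R(\delta))$ in $H^1(K,T_n)$ maps into $H^1_g(K,V_n)$ for every $n$, then $c=0$.
\end{prop}
\begin{proof}
The character $\chi_S^{-1}\epsilon$ is crystalline, of weight $0$ at $S$ and $1$ at $J$. By \cite[Th\'eor\`eme 1.4]{Bre00} the module $o_E(\chi_S^{-1}\epsilon)$ is the Tate module of a $p$-divisible group $\cG$ over $o_K$. Since $J\neq\emptyset$ the character is infinitely ramified, so $\cG$ has no \'etale part and is a formal group.

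Let $M_n^*=\Hom_{\ZZ_p}(M_n,\ZZ_p)$ and let $\cG_n=\cG\otimes_{o_E}M_n^*$ be the corresponding unramified twist of a power of $\cG$. It is a formal group over $o_{K_n}$ with Tate module $T_n^*(1)$. Let $A_n$ be its group of points in the maximal ideal of $\overline{K}$. By Tate's full faithfulness theorem \cite{Tat67}, the action of $G_K$ on $T_n^*(1)$ makes $A_n$ a discrete $G_K$-module with
$$A_n[p^\infty]=T_n^*(1)\otimes\QQ_p/\ZZ_p,$$
and the projections $T_n\to T_m$ induce $G_K$-equivariant maps $A_m\to A_n$ for $n\geq m$.

We first show that the $Q_n$-module $\cG_n(K_n)=A_n^{G_{K_n}}$ is cohomologically trivial. Let $\breve K_n$ be the completion of $K_nK^{\mathrm{ur}}$. We identify $Q_n$ with $\Gal(K_nK^{\mathrm{ur}}/K^{\mathrm{ur}})$. This group commutes with the Frobenius $\phi$ of $K_nK^{\mathrm{ur}}/K_n$. The sequence
$$0\to\cG_n(K_n)\to\cG_n(\breve K_n)\xrightarrow{\phi-1}\cG_n(\breve K_n)\to0$$
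is exact, as one sees on the graded pieces of the filtration by powers of the maximal ideal. Furthermore $\cG_n(\breve K_n)=\cG(\breve K_n)\otimes_{o_E}M_n^*$ with the diagonal action of $Q_n$. Because $R$ is free over $\Lambda$, the modules $M_n$ and $M_n^*$ are free over the group ring $o_E[\Gamma/\Gamma_n]$ of the $p$-Sylow subgroup. Hence $\cG_n(\breve K_n)$ is cohomologically trivial, and so is $\cG_n(K_n)$.

Next we use the theorem of Coates and Greenberg \cite[Theorem 2.13 and Corollary 3.2]{CG96}: over an infinitely ramified $p$-adic Lie extension, the first Galois cohomology of the points of a commutative formal group vanishes. Thus $H^1(K_\infty,A_m)=0$ for every $m$.

Let $y\in H^1(K,A_m[p^\infty])$. Its image in $H^1(K,A_m)$ dies over $K_n$ for some $n\geq m$. Its image in $H^1(K,A_n)$ then lies in $H^1(Q_n,\cG_n(K_n))=0$. Hence the image $y_n$ of $y$ in $H^1(K,A_n[p^\infty])$ comes from a class in the image of the Kummer map
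$$A_n^{G_K}\otimes\QQ_p\to H^1(K,V_n^*(1)).$$
This image is contained in $H^1_e(K,V_n^*(1))$, by \cite[Example 3.10.1]{BK90} applied over $K_n$. The latter group is orthogonal to $H^1_g(K,V_n)$ by \cite[Proposition 3.8]{BK90}. We obtain
$$\langle c_m,y\rangle=\langle c_n,y_n\rangle=0$$
for the local Tate pairings. Since $y$ was arbitrary, $c_m=0$. Finally $H^1(K,R(\delta))=\varprojlim_mH^1(K,T_m)$ by compactness, so $c=0$.
\end{proof}

\begin{cor}\label{cor:norms}
Let $(R,\delta)$ be any Lubin--Tate family and let $c\in H^1(K,R(\delta))$. Suppose that $c_x\in H^1_g(K,\delta_x)$ for all points $x\in\fY_S^\circ$ above characters of the form $\chi_S\eta$. Then $c$ is $R$-torsion.
\end{cor}
\begin{proof}
The representation $V_n$ is the sum of the fibres of $R(\delta)$ at certain points $\kappa=\chi_S\eta$. If $\Delta(\kappa)=0$, then $\Delta c$ vanishes in the fibre at $\kappa$. Otherwise the fibre is the sum of the $\delta_x$ with $x$ above $\kappa$. Hence $\Delta c$ maps into $H^1_g(K,V_n)$ for every $n$.

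The subring $R'=\Lambda[\alpha]$ is free over $\Lambda$, since the minimal polynomial of $\alpha$ lies in $\Lambda[X]$, and $(R',\delta)$ is a Lubin--Tate family. An $R'$-linear map $\lambda\colon R\to R'$ induces a $G_K$-equivariant map $R(\delta)\to R'(\delta)$, and Proposition \ref{prop:norms} gives $\lambda(\Delta c)=0$. As $R$ is a finitely generated torsion free $R'$-module, the multiplication by some $0\neq b\in R'$ on $R$ factors through a finite free $R'$-module. Therefore $b\Delta c=0$.
\end{proof}

\subsection{The partially de Rham locus}

\begin{thm}\label{thm:local}
Let $(R,\delta)$ be a Lubin--Tate family and suppose that $c\in H^1(K,R(\delta))$ is not $R$-torsion. Let $Z$ be the set of $x\in\fY_S$ such that $c_x$ is de Rham at $J$. Then the image of $Z$ in $\fX_S$ is a nowhere dense closed analytic subset.
\end{thm}
\begin{proof}
Consider the extension of $R$ by $R(\delta)$ defined by $c$. Over a reduced affinoid in $\fY_S$ its Sen operator is an endomorphism of a finite projective module, whose formation commutes with specialisation (cf. \cite[Section 4.1]{BC08}). By Lemma \ref{lem:sen} (ii) the set $Z$ is the vanishing locus of its components at $J$. Hence $Z$ is closed analytic, and so is its image under the finite map $\fY_S\to\fX_S$.

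Suppose that the image is not nowhere dense. Then it is all of the smooth connected space $\fX_S$, and $Z\cap\fY_S^\circ$ has dimension $|S|$. By Proposition \ref{prop:connected} the space $\fY_S^\circ$ is smooth and connected of this dimension, so $\fY_S^\circ\subset Z$.

Let $x\in\fY_S^\circ$ lie above a character $\chi_S\eta$. Then $c_x$ is de Rham at $J$, and it is de Rham at $S$ by Lemma \ref{lem:sen} (i). Corollary \ref{cor:norms} now shows that $c$ is torsion, a contradiction.
\end{proof}

\section{Finiteness in partial weight one}

We return to the totally real field $F$ and the odd inert prime $p$, which is prime to $\fn$. We put $K=F\otimes\QQ_p$. We fix an isomorphism $\CC\cong\overline{\QQ}_p$, which identifies the two meanings of $\Sigma$.

\subsection{Preliminaries on Hida families}

Let $\mathrm{Cl}$ be the Galois group of the narrow ray class field of $F$ of conductor $\fn p^\infty$ and let $\mathbf{G}=o_K^\times\times\mathrm{Cl}$. We enlarge $E$ such that it contains the values of all characters of the torsion subgroup of $\mathbf G$ and of all narrow ray class characters modulo $\fn$.

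Let $\TT$ be Hida's reduced nearly ordinary cuspidal Hecke algebra of tame level $\fn$ over $o_E$, generated by the Hecke operators away from $\fn$. It carries a continuous two-dimensional pseudo-character $T\colon G_F\to\TT$ with determinant $D$, and we have $T|_{G_K}=\delta_1+\delta_2$ for two continuous characters $\delta_i\colon G_K\to\TT^\times$. We put $\delta=\delta_1/\delta_2$. By a point we mean a continuous $o_E$-algebra homomorphism $x$ to $\overline{\QQ}_p$, and $\rho_x$ is the semisimple representation with trace $T_x$.

\begin{thm}[\cite{Hid89a}, \cite{Hid89b}]\label{thm:hida}
The following hold.
\begin{enumerate}
\item The character $D$ and the restriction of $\delta$ to inertia, viewed on $o_K^\times$ via $\chi$, make $\TT$ a finite $o_E\llbracket\mathbf G\rrbracket$-algebra. Each irreducible component of $\operatorname{Spec}\TT$ surjects onto one of $\operatorname{Spec}o_E\llbracket\mathbf G\rrbracket$.
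\item Let $x$ be a point such that $D_x\epsilon^{-1}$ has finite order and $\delta_x\epsilon^{-1}$ has finite order on inertia. Then $x$ comes from a nearly ordinary cusp form of parallel weight two. The representation $\rho_x$ is irreducible, and its restriction to $G_K$ has $\delta_{1,x}$ as a subrepresentation and $\delta_{2,x}$ as the quotient.
\item The set of points is stable under twisting by continuous characters of $\Gal(F(\mu_{p^\infty})/F)$.
\end{enumerate}
\end{thm}

Hida uses $\delta_2$ in place of $\delta=D\delta_2^{-2}$. This changes the structure map by an endomorphism of $\mathbf G$ with finite kernel and cokernel, which does not affect (1). The points in (2) are Zariski dense by (1). Property (3) follows from this density, since nearly ordinary forms can be twisted by characters of finite order and $p$-power conductor.

Let $f$ be a newform of partial weight one $\bk$, of level dividing $\fn$ and with character $\psi_f$. Put $k_0=\max_\sigma k_\sigma$. We normalise the Hecke eigenvalues such that $\det\rho_f=\psi_f\epsilon^{k_0-1}$.

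\begin{defn}
We say that $f$ is \textbf{$p$-ordinary} if its Hecke polynomial $X^2-a_p(f)X+\psi_f(p)p^{d(k_0-1)}$ has a root of valuation $\sum_\sigma(k_0-k_\sigma)/2$.
\end{defn}

\begin{prop}\label{prop:point}
If $f$ is $p$-ordinary, there is a point $x=x_f$ with $\rho_x=\rho_f\otimes\epsilon^{(1-k_0)/2}$, with $D_x=\psi_f$, and with $\delta_x=\prod_\sigma(\sigma\circ\chi)^{k_\sigma-1}$ on inertia. The representation $\rho_x$ is irreducible and its restriction to $G_K$ is de Rham.
\end{prop}
\begin{proof}
Let $H$ be a lift of a power of the Hasse invariant and let $f'$ be the ordinary $p$-stabilisation of $f$. As in \cite{Jar97}, the forms $f'H^{p^n}$ have regular weight and converge to $f'$. Hence $f'$ is an eigenvector in the space of nearly ordinary $p$-adic cusp forms, on which $\TT$ acts (cf. \cite[Section 3]{Hid91}). It defines a point, and we twist it by Theorem \ref{thm:hida} (3).

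The valuations of the two roots of the Hecke polynomial differ by $\sum_\sigma(k_\sigma-1)>0$. So the local component of $f$ at $p$ is a principal series induced from two distinct characters. For weakly regular, odd, essentially self-dual cusp forms, which include forms of partial weight one, this implies that the Galois representation is potentially crystalline at $p$ by \cite[Theorem 6.11.2]{BP21}.

If $\rho_x$ were reducible, it would be a sum of two de Rham characters of $G_F$. These have parallel weights because $F$ is totally real, and so would $\delta_x$. But the $k_\sigma$ are not all equal.
\end{proof}

\begin{lem}\label{lem:families}
There is a finite set $\mathcal{F}$ of quotients $R$ of $\TT$ such that every point $x_f$ factors through one of them, and such that for $R\in\mathcal F$ the pair $(R,\delta)$ is a Lubin--Tate family and $D$ is a character of finite order with values in $o_E^\times$.
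\end{lem}
\begin{proof}
The character $\psi_f$ and the restriction of $\delta_{x_f}$ to the roots of unity in $o_K^\times$ define a $\Lambda$-algebra map $o_E\llbracket\mathbf G\rrbracket\to\Lambda$. There are finitely many possibilities for its kernel $P$. Choose an irreducible component of $\operatorname{Spec}\TT$ containing $x_f$. It is finite and surjective over an irreducible component of $\operatorname{Spec}o_E\llbracket\mathbf G\rrbracket$, which is normal. By going down there is a prime $\mathfrak P\subset\ker x_f$ of $\TT$ above $P$. We let $\mathcal F$ consist of the rings $\TT/\mathfrak P$ for the finitely many primes $\mathfrak{P}$ above the possible $P$.
\end{proof}

\subsection{The extension class}

For $g\in G_F$ and $h\in G_K$ we put
$$c_g(h)=\delta_2(h)^{-1}T(gh)-T(g)\in\TT.$$
The cocycle relation for $c_g$ is a form of the ordinarity condition for pseudo-characters (cf. \cite{WWE17}).

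\begin{lem}\label{lem:cocycle}
Each $c_g$ is a continuous cocycle with values in $\TT(\delta)$. Let $x$ be a point such that $\rho_x$ is irreducible and $\delta_x\neq1$. Then $\rho_x|_{G_K}$ is an extension of $\delta_{2,x}$ by $\delta_{1,x}$. Its class spans the same subspace of $H^1(K,\delta_x)$ as the classes of the $c_{g,x}$ for $g\in G_F$.
\end{lem}
\begin{proof}
For a point $x$ let $B(h)=\delta_{2,x}(h)^{-1}\rho_x(h)-1$, so that $c_{g,x}(h)=\operatorname{tr}(\rho_x(g)B(h))$. Suppose that $\rho_x|_{G_K}$ is an extension as in the statement, given by a cocycle $b$. In a suitable basis we have
$$B(h)=\begin{pmatrix}\delta_x(h)-1&b(h)\\0&0\end{pmatrix}.$$
Writing $\rho_x(g)=(g_{ij})$ we get
\begin{equation}\label{eq:cg}
c_{g,x}(h)=g_{11}(\delta_x(h)-1)+g_{21}b(h).
\end{equation}
This applies to the dense set of points in Theorem \ref{thm:hida} (2). As $\TT$ is reduced, $c_g$ is a cocycle.

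Now let $\rho_x$ be irreducible with $\delta_x\neq1$. The $\rho_x(g)$ span the matrix algebra, so the cocycle relations give $B(hh')=B(h)+\delta_x(h)B(h')$. By definition we also have $B(hh')=B(h)+\delta_{2,x}(h)^{-1}\rho_x(h)B(h')$. Hence $G_K$ acts by $\delta_{1,x}$ on the sum of the images of the $B(h')$, and by $\delta_{2,x}$ on the quotient. Since the trace is $\delta_{1,x}+\delta_{2,x}$ and the two characters differ, both spaces are lines. Thus \eqref{eq:cg} applies. By irreducibility $g_{21}\neq0$ for some $g$, which gives the last assertion.
\end{proof}

\begin{defn}
We call $R\in\mathcal F$ \textbf{split} if the class of $c_g$ in $H^1(K,R(\delta))$ is $R$-torsion for every $g\in G_F$.
\end{defn}

\begin{lem}\label{lem:split}
Let $R$ be split and let $x$ be a point of $R$ such that $\rho_x$ is irreducible and $\delta_x\neq1$. Then $\rho_x|_{G_K}\cong\delta_{1,x}\oplus\delta_{2,x}$.
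\end{lem}
\begin{proof}
A non-zero multiple of $c_g$ is a coboundary and $R$ is a domain. Hence
$$c_g(h)(\delta(h')-1)=c_g(h')(\delta(h)-1)$$
in $R$ for all $h,h'\in G_K$. Choosing $h'$ with $\delta_x(h')\neq1$ shows that $c_{g,x}$ is a coboundary. Now apply Lemma \ref{lem:cocycle}.
\end{proof}

\subsection{Split families and complex multiplication}

We need the following two results.

\begin{thm}[Zhao \cite{Zha14}]\label{thm:zhao}
Let $f$ be a nearly ordinary Hilbert cusp form of parallel weight two without complex multiplication. Suppose that $d$ is odd or that $f$ is square integrable at some finite place. Then $\rho_f|_{G_K}$ is indecomposable.
\end{thm}

\begin{thm}[Pilloni--Stroh \cite{PS16}]\label{thm:ps}
Let $p\geq7$ and let $\rho\colon G_F\to\operatorname{GL}_2(\overline{\QQ}_p)$ be continuous, totally odd and unramified almost everywhere, with finite image of inertia at $p$. Suppose that $\bar\rho$ comes from a nearly ordinary Hilbert modular form and is irreducible on $G_{F(\mu_p)}$. Then $\rho$ has finite image.
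\end{thm}

In case (C) the next proof is the argument of Ghate and Vatsal \cite{GV04}.

\begin{prop}\label{prop:CM}
Let $f$ be $p$-ordinary of partial weight one and suppose that $x_f$ is a point of a split family $R\in\mathcal F$. If one of \textup{(A)}, \textup{(B)}, \textup{(C)} holds, then $f$ has complex multiplication.
\end{prop}
\begin{proof}
We first produce a Zariski dense set of points $y$ of $R$ such that $\rho_y$ is induced from a quadratic extension of $F$. Note that the points above a Zariski dense subset of $\operatorname{Spec}\Lambda$ are Zariski dense in $\operatorname{Spec}R$, and that they stay dense after removing the zeros of a non-zero element. Both facts hold because $R$ is a domain which is finite over $\Lambda$.

Assume (A) or (B) and consider the points $y$ above the characters $N_{K/\QQ_p}\cdot\eta$. They are dense by Lemma \ref{lem:isometry}. Choose a character $\xi$ of $\Gal(F(\mu_{p^\infty})/F)$ such that $\xi^2\epsilon^{-1}$ has finite order. By Theorem \ref{thm:hida} the representation $\rho_y\otimes\xi$ is attached to a nearly ordinary cusp form $f_y$ of parallel weight two. It is irreducible, and it splits on $G_K$ by Lemma \ref{lem:split}. In case (A), Theorem \ref{thm:zhao} shows that $f_y$ has complex multiplication.

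In case (B) there are $h,h'\in G_{F_v}$ and $g\in G_F$ such that $T(ghh')-T(gh'h)$ is non-zero at $x_f$, since $\rho_f$ is irreducible. We discard the points $y$ at which this element vanishes. For the others $\rho_y(G_{F_v})$ is non-abelian. By local-global compatibility (cf. \cite{Car86}, \cite{Tay89}) the form $f_y$ is then not a principal series at $v$. Indeed, a reducible two-dimensional representation of $G_{F_v}$ with finite image of inertia has abelian image. So Theorem \ref{thm:zhao} applies again.

Assume (C) and consider the dense set of points $y$ above the characters $\eta\neq1$. The ring $R$ is local, so $\bar\rho_y$ is conjugate to a twist of $\bar\rho_f$ and to a twist of the residual representation of one of the above forms of weight two. In particular $\rho_y$ is irreducible, and it splits on $G_K$ by Lemma \ref{lem:split}. The characters $\delta_{1,y}$ and $\delta_{2,y}$ have finite order on inertia, because their product and their quotient do. By Theorem \ref{thm:ps} the image of $\rho_y$ is finite. Its projective image is not cyclic and contains an element of order $p\geq7$. Hence it is dihedral.

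In all cases the quadratic extensions which occur are unramified at the finite places not dividing $\fn p$, so they are finite in number. One of them, say $M$, occurs for a dense set of points. Then $T$ vanishes on $G_F\setminus G_M$ in $R$, and $\rho_f$ is induced from a character of $G_M$. This character is de Rham. If $M$ had a real place, its Hodge--Tate weights would all be equal, which contradicts $k_0>1$. Hence $M$ is a CM field.
\end{proof}

\subsection{Counting weights}

\begin{thm}\label{thm:main}
Let $r=|S|$. There is a set $\mathcal{B}$ of weights, of which $O(X^{r-1})$ have all entries at most $X$, with the following property. Let $f$ be a $p$-ordinary newform of level dividing $\fn$ and of weight $\bk\notin\mathcal B$, where $k_\sigma=1$ exactly for $\sigma\in J$. Then $\rho_f|_{G_K}$ is a sum of two characters. If one of \textup{(A)}, \textup{(B)}, \textup{(C)} holds, then $f$ has complex multiplication.
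\end{thm}
\begin{proof}
For each non-split $R\in\mathcal F$ choose $g$ such that the class of $c_g$ is not $R$-torsion, and apply Theorem \ref{thm:local} to it. Let $Y\subset\fX_S$ be the union of the resulting finitely many nowhere dense analytic subsets.

For $s$ in the closed unit polydisc of dimension $r$ we put
$$\kappa_s(\gamma)=\exp\Big(\sum_{\tau\in S}(s_\tau-1)\,\tau(\log\gamma)\Big).$$
The series converges because $p$ is odd, and $s\mapsto\kappa_s$ is an open immersion into $\fX_S$. The preimage of $Y$ is therefore contained in the zero set of a non-zero element $u$ of the Tate algebra in $r$ variables over $E$. Let $\mathcal B$ be the set of weights with $k_\sigma=1$ for $\sigma\in J$ and $u((k_\tau)_{\tau\in S})=0$.

If $r=1$, then $\mathcal B$ is finite by Weierstrass preparation. In general the zeros of $u$ in $\ZZ_p^r$ form an analytic subset of dimension at most $r-1$. Such a set meets $O(p^{n(r-1)})$ residue classes modulo $p^n$ by \cite[Th\'eor\`eme 8]{Ser81}. Taking $p^{n-1}\leq X<p^n$ gives the bound for $\mathcal B$.

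Let $f$ be as in the statement. By Lemma \ref{lem:families} the point $x_f$ lies on some $R\in\mathcal F$, and it lies above $\kappa_s$ for $s=(k_\tau)_{\tau\in S}$. By Proposition \ref{prop:point} and Lemma \ref{lem:cocycle} all classes $c_{g,x_f}$ are de Rham. If $R$ were not split, we would have $\kappa_s\in Y$ and hence $\bk\in\mathcal B$. So $R$ is split, and the claims follow from Lemma \ref{lem:split} and Proposition \ref{prop:CM}.
\end{proof}

\begin{cor}\label{cor:finite}
There are only finitely many $p$-ordinary newforms without complex multiplication, of level dividing $\fn$ and with at most one weight different from $1$, which satisfy one of \textup{(A)}, \textup{(B)}, \textup{(C)}.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to each of the $d$ sets $S=\{\tau\}$. Only finitely many weights remain, and each of them carries finitely many newforms of level dividing $\fn$.
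\end{proof}

\begin{rem}
Forms with complex multiplication have to be excluded. Let $M/F$ be a CM extension in which $p$ splits and let $\tau\in\Sigma$. For a suitable fixed conductor prime to $p$ and every odd $k$, there is a Hecke character of $M$ of infinity type $(z/\bar z)^{(k-1)/2}$ above $\tau$ and trivial infinity type elsewhere. For $k>1$ its automorphic induction is $p$-ordinary of weight $(k,1,\dots,1)$ and of bounded level.
\end{rem}

\end{document}
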